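\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\avg}[1]{\langle#1\rangle}
\newcommand{\rC}{r^{\mathrm C}}
\newcommand{\rI}{r^{\mathrm I}}
\newcommand{\dr}{\Delta r}
\newcommand{\Fh}{\hat F}
\newcommand{\Ft}{\tilde F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\title{Random maps and attractors in random Boolean networks of arbitrary
connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The attractors of a random Boolean network with one input per node are
governed by the loops of a random map, and their statistics are known
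exactly. Networks with many inputs per node have been observed to behave in
much the same way. We prove this correspondence for all attractors at once,
however long they are and however small their basins. Consider any rule
distribution with finite mean in-degree, a globally stable interior mean
field equilibrium, and sensitivity $r<1$. With high probability all
attractors lie in one subcube of the state space, and the network on this
subcube converges in total variation to a single-input network with a finite
random number of nodes. This yields the joint limit law of the numbers of
attractors of all lengths. For critical Kauffman networks with $N$ nodes and
any in-degree $K\ge2$, the subcube has dimension of order $N^{2/3}$, and the
logarithm of the number of attractors is of order $N^{1/3}$. The proofs do
not rely on the propagation of constant rules, which is known to fail for
$K\ge5$.
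\end{abstract}

\maketitle

\section{Introduction}

Random Boolean networks serve as minimal models of gene regulation, and of
disordered dynamics in general \cite{Kauffman69,Derrida86}. The oldest
questions about them concern the number and the lengths of their attractors.

In the networks considered here, each of $N$ nodes independently draws a
Boolean rule and a random list of inputs. The nodes are updated in parallel,
so each of the $2^N$ initial states ends on a cycle. A parameter $r$, the mean
number of nodes that respond when one node is flipped, separates subcritical
networks ($r<1$) from chaotic ones ($r>1$).

In this work we show that a subcritical network of any connectivity has, in
the limit of large $N$, the same attractor statistics as a network with one
input per node. We also show that a critical Kauffman network of any
connectivity reduces to about $N^{2/3}$ nodes, nearly all of which have one
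input, and we determine the order of the logarithm of its number of
attractors.

Networks with connectivity one were solved in \cite{Flyvbjerg88a}.
Samuelsson and Troein \cite{ST05} found an exact formula for the average of
any product of observables over the loops of such a network. From it they
obtained the arithmetic and geometric means of the number of states on
cycles. See \cite{Fink23,Bavisetty26} for later work on the critical
single-input case. In \cite{ST05}, simulations also showed that multi-input
networks follow the single-input results closely, in distribution as well as
on average, provided that the size is changed to $N^{2/3}$ in the critical
case. A proper explanation was left open.

For multi-input networks, the mean number of cycles of a fixed length was
calculated in \cite{ST03,Kauffman04}. Marcus, Turner, Bunin and Derrida
\cite{Marcus26} recently used short loops to obtain the distribution of the
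number of fixed points in the frozen phase. Such calculations treat one
cycle length at a time. They cannot be summed to bound the total number of
attractors, whose mean already diverges for $r>1/2$ \cite{Kauffman04,ST05}.
Rigorous work goes back to \cite{Luczak91}. Lynch proved that cycles are
typically short in subcritical two-input networks \cite{Lynch93}. For general
in-degree, he proved that most nodes freeze when the initial state is random
\cite{Lynch07}. A random initial state, however, says nothing about
attractors with small basins.

The established way to control all attractors is decimation: one starts from
the constant rules and iteratively removes the nodes that they force
\cite{Flyvbjerg88b,Lynch02}. The exponents $2/3$ and $1/3$ for the numbers of
nonfrozen and relevant nodes were derived in this way, by continuum
approximations, in \cite{Kaufman05,Mihaljev06}. M\"oller and Drossel
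\cite{Moller13} showed that decimation stalls in critical Kauffman networks
with $K\ge5$ inputs, and that it also stalls in some subcritical networks.
Their simulations and mean field arguments, based on random initial states,
indicated that a frozen core forms nonetheless. The theorems below cover
these cases.

Several of our tools are borrowed. The counting of labellings in Appendix A
is modelled on the entropy inequalities of Backhausz and Szegedy
\cite{BS14,BS16}. We combine it with the energy increment method behind
regularity lemmas \cite{Frieze99,Alon00}, applied to time. The explorations in
Appendices B and D are of the kind used for epidemics \cite{Sellke83}. The
count of fixed points in Appendix C extends those of
\cite{Kauffman04,Marcus26}.

\section{Theory}

We first define the ensembles. We then locate a subcube that contains every
attractor, and finally we describe the network inside this subcube. Proofs
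of the three theorems are given in the appendices.

\subsection{Basic Network Properties}

A \emph{rule} is a function $f:\{0,1\}^K\to\{0,1\}$, with any $K\ge0$. An
\emph{ensemble} is a probability distribution on rules that does not depend on
$N$ and has $\avg K<\infty$. Node $i$ draws a rule $f_i$. Each of its input
\emph{slots} $j=1,\dots,K$ draws a \emph{source} $a_{ij}$ uniformly among all
$N$ nodes. All choices are independent, so sources may repeat. The dynamics is
\begin{equation}
F(x)_i=f_i(x_{a_{i1}},\dots,x_{a_{iK}}).
\end{equation}
We write $C_L$ for the number of attractors of length exactly $L$, and
$C=\sum_LC_L$. As in \cite{ST05}, $\Omega_L$ counts the states with
$F^L(x)=x$ for $L\ge1$, and $\Omega_0$ counts all periodic states. The
fraction of ones in $x$ is $\rho(x)$, and $d(x,y)$ is the fraction of nodes
where $x$ and $y$ differ. An event is \emph{exponentially likely} if, for
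some $c>0$, it has probability at least $1-e^{-cN}$ for all large $N$.

Let $q(\rho)$ be the probability that a random rule returns $1$ when its inputs
are independently $1$ with probability $\rho$. We assume throughout that
there is a $\rho^*\in(0,1)$ such that
\begin{equation}\label{eq:M}
\lim_{t\to\infty}q^{t}(\rho)=\rho^*\quad\text{for every }\rho\in[0,1],
\end{equation}
where $q^t$ is the $t$th iterate. Put $\rho_1=\rho^*$ and $\rho_0=1-\rho^*$.

Draw a rule, and draw its inputs independently with density $\rho^*$. With
the other inputs fixed, the rule copies, inverts or ignores the value in a
given slot. Let $\rC$ and $\rI$ be the mean numbers of slots that are copied
and inverted. Following \cite{Kauffman04,ST05}, set
\begin{equation}
r=\rC+\rI,\qquad \dr=\rC-\rI=q'(\rho^*).
\end{equation}

An ensemble is \emph{symmetric} if negating any input of a rule leaves its
probability unchanged. Then $q$ is constant and $\dr=0$, and
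eq.~\eqref{eq:M} holds as soon as some rule is not constant. We treat two
classes.
\begin{itemize}
\item A \emph{subcritical} ensemble is any ensemble with $0<r<1$.
\item A \emph{critical} ensemble is a symmetric ensemble with bounded
in-degree and $r=1$. We also require that some rule of positive probability
becomes XOR or its negation when all but two inputs are suitably fixed.
\end{itemize}
In the Kauffman model, $K$ is fixed and the entries of the truth table are
independently $1$ with probability $p\in(0,1)$. It is symmetric, with
$r=2Kp(1-p)$, and it belongs to one of the two classes whenever $r\le1$.
Power law in-degrees with exponent above $2$ are allowed in the subcritical
class.

\subsection{Trap Spaces and the Frozen Core}

A \emph{ternary state} $z\in\{0,1,*\}^N$ describes the subcube $[z]$ in which
the starred nodes are free. We write $z\preceq z'$ if $[z]\subseteq[z']$.
Let the slots of node $i$ that have starred sources vary independently, and
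fill the other slots from $z$. If $f_i$ is then constantly $b$, we set
$\Fh(z)_i=b$, and otherwise $\Fh(z)_i=*$. The map $\Fh$ is monotone, and
$F([z])\subseteq[\Fh(z)]$.

If $\Fh(z)\preceq z$, we call $z$ a \emph{trap space}. The iterates of a trap
space decrease to a \emph{ternary fixed point}, a solution of $\Fh(z)=z$. The
\emph{reduced network} of a trap space is the restriction of $F$ to $[z]$,
with the starred nodes numbered in increasing order.

Decimation is the iteration of $\Fh$ from the state with $N$ stars, and it
ends at the largest ternary fixed point. That fixed point may be useless,
with nearly every node starred. We use instead the largest of the
\emph{small} ternary fixed points. Fix a sufficiently small $\delta_0>0$,
depending only on the ensemble. Among the ternary fixed points with at most
$\delta_0N$ stars, let $z^\circ$ have the most stars, with ties broken by a
fixed convention. If there is none, let $z^\circ$ consist of stars only. Let
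$N'$ be the number of stars in $z^\circ$.

\begin{theorem}\label{th:freeze}
Consider a subcritical or critical ensemble. For every $\delta>0$ there is a
$T$, independent of $N$, for which the following is exponentially likely.
We have $N'\le\delta N$, and every attractor lies in $[z^\circ]$. For every
initial state $y$ and every $t\ge T$, the state $F^t(y)$ agrees with
$z^\circ$ at all but $\delta N$ nodes.
\end{theorem}

Thus the attractors of the network are exactly those of the reduced network
of $z^\circ$.

The annealed approximation \cite{Derrida86} does not give this directly,
because the states of an attractor depend on the network. A union bound over
initial states also fails: a large loop is paid for only once, and can then
sustain activity forever. Appendix A gets around this by replacing a
trajectory with suitable time averages, which are recurrent. Appendix B then
shows that a state close to the frozen configuration cannot escape from it.

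\subsection{Products of Loop Observables}

\begin{theorem}\label{th:sub}
In a subcritical ensemble, the reduced network of $z^\circ$ converges in total
variation, as $N\to\infty$, to the following network. Its size has the law
\begin{equation}\label{eq:size}
P_\infty(N'=k)=(1-r)\frac{(rke^{-r})^k}{k!},\qquad k=0,1,\dots,
\end{equation}
with $0^0=1$. Given $N'=k$, each node independently picks one uniform source
among the $k$ nodes. It copies this source with probability $\rC/r$ and
inverts it otherwise. Moreover, there are $\theta<1$ and $c>0$ such that,
uniformly in $k$,
\begin{equation}\label{eq:tail}
P(N'\ge k)=O(\theta^k+e^{-cN}).
\end{equation}
\end{theorem}

The graph of the limiting network is a random map. Call a loop positive or
negative according to whether its number of inverters is even or odd, and put
\begin{equation}
p^\pm_\lambda=\tfrac12[r^\lambda\pm(\dr)^\lambda].
\end{equation}
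Given $N'=k$, the mean number of ordered lists of distinct loops with
prescribed lengths $\lambda_i$ and signs $s_i$ is
\begin{equation}\label{eq:fact}
\frac{k(k-1)\cdots(k-m+1)}{k^m}
\prod_i\frac{p^{s_i}_{\lambda_i}}{\lambda_ir^{\lambda_i}},
\qquad m=\sum_i\lambda_i .
\end{equation}
Lagrange inversion gives the standard identity
\begin{equation}\label{eq:tree}
\sum_{j\ge0}\frac{(j+m)^j(re^{-r})^j}{j!}=\frac{e^{mr}}{1-r}.
\end{equation}
The case $m=0$ shows that eq.~\eqref{eq:size} is normalized. For general $m$,
it shows that the first factor of eq.~\eqref{eq:fact} has mean $r^m$. Hence the
numbers of positive and negative loops of length $\lambda$ have the factorial
moments of \emph{independent Poisson variables with means
$p_\lambda^\pm/\lambda$}, and so they have that law.

Let $G$ be a product, over the loops of the reduced network, of factors
$g^\pm_\lambda$ with $|g_\lambda^\pm|\le1$. Set $G=0$ if the reduced network
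is not a single-input network. Then
\begin{equation}\label{eq:G}
\lim_{N\to\infty}\avg G_N=(1-r)\exp\sum_{\lambda\ge1}
\frac{p^+_\lambda g^+_\lambda+p^-_\lambda g^-_\lambda}{\lambda}.
\end{equation}
This is the large-$N$ limit of the central formula of \cite{ST05}. It was
derived there for in-degree one, and it now holds for every subcritical
ensemble.

\section{Results}

\subsection{Subcritical Networks}

The attractors of a single-input network are determined by its loops.
Theorems \ref{th:freeze} and \ref{th:sub} therefore imply that \emph{the whole
sequence $(C_1,C_2,\dots)$ converges in total variation} to the corresponding
sequence for the Poisson collection of loops above. The limit depends on the
ensemble only through $r$ and $\dr$. In particular, the total number of
attractors and the length of the longest attractor are bounded in probability
for every $r<1$.

A loop of length $\lambda$ contributes a factor $2^{\gcd(\lambda,L)}$ to
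$\Omega_L$. The exception is a negative loop with $L/\gcd(\lambda,L)$ odd,
which contributes $0$ \cite{ST05}. For $L\ge0$ and $0\le w\le1$,
eq.~\eqref{eq:G} thus gives
\begin{equation}
\lim_{N\to\infty}\avg{w^{\log_2\Omega_L}\,1[\Omega_L\ne0]}_N
=\mathcal F_L(w)\equiv
(1-r)\exp\sum_{\lambda\ge1}\frac{w^{\gcd(\lambda,L)}}{\lambda}\times
\begin{cases}
r^\lambda,&L/\gcd(\lambda,L)\text{ even},\\
p_\lambda^+,&\text{otherwise}.
\end{cases}
\end{equation}
Since $\Omega_L\le2^{N'}$ and $N'\le N$, eq.~\eqref{eq:tail} makes
$\log_2\Omega_L$ uniformly integrable on $\{\Omega_L\ne0\}$. The geometric
mean of the nonzero $\Omega_L$ therefore converges too:
\begin{equation}
P(\Omega_L\ne0)\to\mathcal F_L(1),\qquad
\avg{\Omega_L}^{\mathrm G}_N\to2^{\mathcal F_L'(1)/\mathcal F_L(1)} .
\end{equation}
For $L=0$ we have $\mathcal F_0(w)=(1-r)/(1-rw)$, so that
\begin{equation}
P(\Omega_0=2^m)\to(1-r)r^m,\qquad
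\avg{\Omega_0}^{\mathrm G}_N\to2^{r/(1-r)} .
\end{equation}

As a last example, a single-input network has a unique attractor exactly when
it has either no information-conserving loop, or just one, which is negative
and of length $1$ or $2$. Indeed, a positive loop has two fixed points, and a
negative loop of length $\lambda\ge3$ has $2^\lambda>2\lambda$ states. Two
negative loops both have even periods and can be shifted against each other.
Consequently,
\begin{equation}
P(C=1)\to(1-r)\Bigl[1+\frac{r-\dr}2+\frac{r^2-(\dr)^2}4\Bigr].
\end{equation}

\subsection{Critical Networks}

At $r=1$ the reduced network grows with $N$.

\begin{theorem}\label{th:crit}
Consider a critical ensemble, such as the Kauffman model with any $K\ge2$ and
$2Kp(1-p)=1$. For every $\eps>0$ there is an $A$ such that, for all large
$N$, the following holds with probability at least $1-\eps$:
\begin{equation}
A^{-1}N^{2/3}\le N'\le AN^{2/3},\qquad
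A^{-1}N^{1/3}\le\ln C\le\ln\Omega_0\le AN^{1/3},
\end{equation}
and at most $AN^{1/3}$ nodes of the reduced network have more than one input.
\end{theorem}

This accounts for the choice $N'=N^{2/3}$ in the comparisons of \cite{ST05}.
It also settles the case $K\ge5$ studied in \cite{Moller13}: all but
$O(N^{2/3})$ nodes are frozen, with the same values on every attractor.

\section{Summary and Discussion}

We have shown that the attractors of subcritical and critical random Boolean
networks are confined to one small subcube, whether or not decimation can
find it. Below criticality, the network on this subcube is asymptotically a
single-input network on a random map. The loop formulas of \cite{ST05} then
give the full distribution of the attractor structure. At criticality, a
typical network has $\exp[\Theta(N^{1/3})]$ attractors for every fixed
in-degree $K\ge2$.

The results concern typical networks and geometric means. Arithmetic means of
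$C$ and $\Omega_0$ can be dominated by exponentially rare networks, about
which we make no claim. The constants from Appendix A are very poor, so the
proofs do not explain why the agreement is already good at $N=20$
\cite{ST05}. We have also left out chaotic networks, ensembles that violate
eq.~\eqref{eq:M}, and critical ensembles outside the class defined above.

\appendix

\section{The Mean Field Map along Arbitrary Trajectories}

In this appendix, nodes take values in a finite alphabet $\cA$ of size
$\alpha$. The rules $f:\cA^K\to\cA$ come from any fixed distribution with
$\avg K<\infty$. For a distribution $\mu$ on $\cA$, let $\Phi(\mu)$ be the law
of the output of a random rule with independent inputs of law $\mu$. In the
total variation distance $\|\cdot\|$, the map $\Phi$ has Lipschitz constant at
most $\avg K$. We write $\av$ for a uniform average.

A \emph{soft state} $p=(p_1,\dots,p_N)$ is a list of distributions on $\cA$.
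Ordinary states are lists of point masses. Put $\mu(p)=\av_ip_i$ and
$\|p-p'\|=\av_i\|p_i-p'_i\|$. Let $(\Ft p)_i$ be the law of
$f_i(\xi_1,\dots,\xi_K)$ when the $\xi_j$ are independent with laws
$p_{a_{ij}}$.

\begin{proposition}\label{pr:mf}
For every $\eps>0$ and every sufficiently large fixed $T$, it is
exponentially likely that all trajectories $x(t+1)=F(x(t))$ satisfy
\[
\av_{0\le t<T}\bigl\|\mu(x(t+1))-\Phi(\mu(x(t)))\bigr\|\le\eps .
\]
\end{proposition}

We need four lemmas.

\begin{lemma}\label{le:count}
Let $\cL$ be a finite set of labels, and let $\nu(\ell)$ be the empirical
distribution of $\ell\in\cL^N$. For any weights $W_\nu\ge0$,
\[
\Bigl\langle\sum_{\ell\in\cL^N}\prod_i
W_{\nu(\ell)}(\ell_i\mid f_i,\ell_{a_{i1}},\dots,\ell_{a_{iK}})\Bigr\rangle
\le(N+1)^{|\cL|}\max_\nu
\Bigl\langle\sum_{l\in\cL}W_\nu(l\mid f,\xi_1,\dots,\xi_K)\Bigr\rangle^{N}.
\]
On the right, $\nu$ ranges over empirical distributions, $f$ is a random rule,
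and the $\xi_j$ are independent with law $\nu$.
\end{lemma}

\begin{proof}
For a fixed labelling, the factors are independent and the labels of the
sources have law $\nu$. The mean of the product is therefore
$\prod_iw_\nu(\ell_i)$, where $w_\nu(l)=\avg{W_\nu(l\mid f,\xi)}$. The
labellings with a given $\nu$ contribute at most $[\sum_lw_\nu(l)]^N$, and
$\nu$ takes at most $(N+1)^{|\cL|}$ values.
\end{proof}

A node is \emph{$k$-treelike} if the paths of lengths $0,\dots,k$ that start
there and lead through slots to sources all end at different nodes.

\begin{lemma}\label{le:graph}
Fix $\eta>0$ and $k$. For some $\eta'>0$ it is exponentially likely that
(a) $\|p-p'\|\le\eta'$ implies $\|\Ft p-\Ft p'\|\le\eta$ for all soft states,
and (b) all but $\eta N$ nodes are $k$-treelike.
\end{lemma}

\begin{proof}
(a) For large $D$, it is exponentially likely that at most $\eta N/3$ nodes
have $K>D$. At most $\sqrt{\eta'}N$ nodes $j$ have
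$\|p_j-p'_j\|>\sqrt{\eta'}$. For a fixed set of this size, the probability
that at least $\eta N/3$ nodes have a source in it is at most
$2^N(\avg K\sqrt{\eta'})^{\eta N/3}$. For small $\eta'$ we can sum this over
all sets. Each remaining node contributes a distance of at most
$D\sqrt{\eta'}\le\eta/3$.

(b) Call a node light if $K\le D$. Call it regular if it is $k$-treelike and
every node in its depth-$k$ tree is light and is the source of at most $D$
slots of light nodes. The size of the tree is bounded in probability, and each
of its nodes is the source of at most $\avg K$ further slots on average. So a
given node is regular with probability at least $1-\eta/2$, once $D$ and then
$N$ are large. Redrawing the rule and sources of one node alters the data of
at most $2D+1$ nodes. Each of these lies in the trees of at most
$1+D+\dots+D^k$ regular nodes, before or after the change. The bounded
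differences inequality \cite{McDiarmid89} completes the proof.
\end{proof}

The next lemma shows that recurrent soft states obey the mean field map. It
is important that $m$ and $\delta$ do not depend on $k$.

\begin{lemma}\label{le:rec}
For every $\eps>0$ there are $m$ and $\delta>0$ such that, for each fixed $k$,
the following is exponentially likely. If a soft state $p$ satisfies
$\|\Ft^sp-p\|\le\delta$ for at least $m$ values $s\in\{1,\dots,k\}$, then
$\|\mu(\Ft p)-\Phi(\mu(p))\|\le\eps$.
\end{lemma}

\begin{proof}
Let $\beta=\eps/4$, and let $\eta>0$ be small. For $S\subseteq\{1,\dots,k\}$
with $|S|=m$, for $v\subseteq\cA$, and for a state $y$, define
\begin{align}
Q_i(b)&=\frac\eta\alpha+(1-\eta)\av_{s\in S}1[F^s(y)_i=b],\\
\Delta(y)&=\mu(F(y))(v)-\Phi(\mu(y))(v),\\
Z&=\sum_{y\in\cA^N}e^{\beta N\Delta(y)}\prod_iQ_i(y_i).
\end{align}
Apply Lemma \ref{le:count} with the labels
$\ell_i=(y_i,F(y)_i,\dots,F^k(y)_i)$, whose entries we number $0,\dots,k$.
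The weight has three factors. The first is the indicator that entries
$1,\dots,k$ are the outputs of $f_i$ on entries $0,\dots,k-1$ of the sources.
The second is $Q_i$ evaluated at entry $0$. The third is
$\exp(\beta\{1[\text{entry }1\in v]-\Phi(\nu_0)(v)\})$, where $\nu_0$ is the
law of entry $0$ under $\nu$.

In the sum over one label, the indicator fixes entries $1,\dots,k$, and hence
fixes $Q_i$. The sum of $Q_i$ over entry $0$ is then $1$. By Hoeffding's lemma,
the third factor has mean at most $e^{\beta^2/8}$. Thus
$\avg Z\le N^{O(1)}e^{N\beta^2/8}$, and it is exponentially likely that
$Z\le e^{N\beta^2}$ for all $S$ and $v$.

Fix such a network. Given $p$, let $S$ consist of $m$ of its return times.
Draw the $y_i$ independently from the $p_i$, and write $E$ for this
expectation. Jensen's inequality applied to $\ln Z$ gives
\begin{equation}\label{eq:jensen}
\beta E\Delta(y)\le\beta^2+\av_iE\ln\frac{p_i(y_i)}{Q_i(y_i)} .
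\end{equation}
If $i$ is $k$-treelike, then $y_i,F(y)_i,\dots,F^k(y)_i$ depend on disjoint
sets of coordinates of $y$. They are therefore independent, with laws
$(\Ft^sp)_i$. The $i$th term of eq.~\eqref{eq:jensen} is then the mean
relative entropy of $p_i$ with respect to $Q_i$. Bounding this by the
$\chi^2$ divergence, and splitting into variance and bias, we find that it is
at most
\[
\frac\alpha\eta E\|p_i-Q_i\|_2^2\le\frac{2\alpha}\eta
\Bigl(\eta^2+\frac1m+2\av_{s\in S}\|p_i-(\Ft^sp)_i\|\Bigr).
\]
These terms contribute at most $(2\alpha/\eta)(\eta^2+1/m+2\delta)$ to the
average. We choose $\eta$, and then $m$ and $\delta$, to make this at most
$\beta^2/2$. Every other term is at most $\ln(\alpha/\eta)$, and by Lemma
\ref{le:graph}(b) such terms contribute at most $\beta^2/2$. Hence
$E\Delta(y)\le2\beta=\eps/2$.

Finally, $E\Delta(y)$ differs from $\mu(\Ft p)(v)-\Phi(\mu(p))(v)$ by at most
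$O(N^{-1/2})$ plus the fraction of nodes that are not treelike. We may take
this to be at most $\eps/2$. Maximizing over $v$ proves the lemma.
\end{proof}

We now build soft states from a trajectory $x(0),\dots,x(T-1)$, with times
taken modulo $T$. For a partition $\cB$ of the times into $|\cB|$ classes, let
$x^\cB(t)$ be the average of $x$ over the class of $t$. The energy
$\cE(\cB)=\av_{i,t}\|x_i^\cB(t)\|_2^2$ lies in $[0,1]$. If $\cB'$ refines $\cB$,
orthogonality gives
\begin{equation}\label{eq:energy}
\av_{i,t}\|x_i^{\cB'}(t)-x_i^\cB(t)\|_2^2=\cE(\cB')-\cE(\cB).
\end{equation}
Call $\cB$ \emph{$\zeta$-stable} if no refinement with at most $2|\cB|^2$
classes raises the energy by more than $\zeta^2$. Any $\cB$ can be made
$\zeta$-stable by at most $\zeta^{-2}$ such refinements. The resulting number
of classes is bounded in terms of $|\cB|$ and $\zeta$ alone.

\begin{lemma}\label{le:stable}
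For every $\eta>0$ there is a $\zeta>0$ such that, for each fixed
$T\ge3/\eta$, the following is exponentially likely. For every trajectory and
every $\zeta$-stable partition $\cB$, the soft states $p(t)=x^\cB(t)$ satisfy
$\av_t\|\Ft p(t)-p(t+1)\|\le\eta$.
\end{lemma}

\begin{proof}
Let $\cB'$ sort the times $t$ by the pair of $\cB$-classes of $t$ and $t+1$.
Let $o_i(t)$ be the average of $F(x(\cdot))_i$ over the $\cB'$-class of $t$, and
put
\[
e_i=\av_t\|o_i(t)-(\Ft p(t))_i\|\in[0,1].
\]
We have $F(x(t))=x(t+1)$ except at $t=T-1$. The $\cB'$-average of
$x(\cdot+1)$ at time $t$ is $x^{\cB''}(t+1)$, where $\cB''$ sorts times by
their own class and that of the preceding time. Since $|\cB''|\le|\cB|^2$,
stability and eq.~\eqref{eq:energy} give
\begin{equation}\label{eq:ei}
\av_t\|\Ft p(t)-p(t+1)\|\le\av_ie_i+1/T+\sqrt\alpha\,\zeta .
\end{equation}

For fixed $\cB$, the number $e_i$ is a function $e$ of the rule of node $i$ and
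the histories of its sources. Fix any array of $N$ histories for which $\cB$ is
$\zeta$-stable. We bound the mean of $e$ for a fresh rule $f$ with fresh
uniform sources $a_1,\dots,a_K$. Put $R_{a,b'}(t)=1[x_a(t)=b']-p_a(t)(b')$.
Replace the true inputs by samples from $p(t)$, one slot at a time. The
indicator that $f$ returns $b$ on the true inputs, minus the probability that
it does so on the samples, equals
\[
\sum_{j=1}^K\sum_{b'\in\cA}R_{a_j,b'}(t)\,h_{j,b,b'}(t).
\]
Here $h_{j,b,b'}(t)\in[0,1]$ is the probability of output $b$ with true inputs
before slot $j$, the value $b'$ in slot $j$, and samples after it. It does not
depend on $a_j$.

The function $h_{j,b,b'}$ is an average of indicators $1_I$ of sets of times.
Splitting $\cB'$ by $I$ gives a refinement of $\cB$ with at most $2|\cB|^2$
classes. By stability, the class averages of $R_{a,b'}$ in this refinement have
mean absolute value at most $\zeta$, the mean being over $a$ and $t$. The same
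bound follows for the $\cB'$-averages of $R_{a,b'}1_I$. Since $p(t)$ is
constant on the classes of $\cB'$, we conclude that
$\avg e\le\alpha^2\avg K\zeta$.

Set $\Lambda=3(1+\ln2\alpha)/\eta$. Choose $\zeta$ so that
$e^\Lambda\alpha^2\avg K\zeta\le1$ and $\sqrt\alpha\,\zeta\le\eta/3$. Apply Lemma
\ref{le:count} with the histories as labels. The weight is $\exp(\Lambda e_i)$
times the indicator that the history obeys the rule at times $1,\dots,T-1$. We
set it to zero unless $\cB$ is $\zeta$-stable, a property that depends only on
$\nu$. Only the value at time $0$ is free, so the sum over one label has mean
at most $\alpha(1+e^\Lambda\avg e)\le2\alpha$. The probability that $\cB$ is
$\zeta$-stable for some trajectory with $\av_ie_i>\eta/3$ is therefore at most
\[
N^{O(1)}(2\alpha)^Ne^{-\Lambda\eta N/3}=N^{O(1)}e^{-N}.
\]
There are boundedly many partitions, so eq.~\eqref{eq:ei} completes the proof.
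\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:mf}]
It suffices to obtain a constant multiple of $\eps$. Take $m$ and
$\delta\le\eps$ from Lemma \ref{le:rec}. For each integer $M\ge1$, let
$k_M=\lceil mM/\eps\rceil$. Repeated use of Lemma \ref{le:graph}(a) gives an
$\eta_M>0$ for which it is exponentially likely that all sequences of soft
states obey
\begin{equation}\label{eq:shadow}
\max_{0\le s<k_M}\|\Ft p(s)-p(s+1)\|\le\eta_M\ \Longrightarrow\
\max_{s\le k_M}\|\Ft^sp(0)-p(s)\|\le\delta/2 .
\end{equation}
Let $\zeta_M$ be given by Lemma \ref{le:stable} for $\eta=\eps\eta_M/k_M$.

Divide the distributions on $\cA$ into finitely many cells of diameter at most
$\eps$. Given a trajectory, let $\cB_0$ sort the times by the cell of
$\mu(x(t))$. Let $\cB_{n+1}$ be a $\zeta_{|\cB_n|}$-stable refinement of $\cB_n$,
constructed as above. Some $n\le16\alpha/(\eps\delta)^2$ has an energy increment
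of at most $(\eps\delta)^2/(16\alpha)$. For this $n$,
\begin{equation}\label{eq:close}
\av_t\|x^{\cB_{n+1}}(t)-x^{\cB_n}(t)\|\le\eps\delta/4 .
\end{equation}
The number $M=|\cB_n|$ is at most some $M^*$ that is independent of $N$, $T$ and
the trajectory. Fix any $T$ that exceeds $1/\eps$, $k_M$ and
$3k_M/(\eps\eta_M)$ for all $M\le M^*$. Assume the finitely many exponentially
likely events that correspond to $M\le M^*$.

Write $p=x^{\cB_{n+1}}$ and $k=k_M$. We discard three sets of times, each of
density at most $\eps$.
\begin{enumerate}
\item Times with $\|p(t)-x^{\cB_n}(t)\|>\delta/4$. Here we use
eq.~\eqref{eq:close}.
\item Times $t$ that survive step 1, but for which fewer than $m$ of
$t+1,\dots,t+k$ survive step 1 and share the $\cB_n$-class of $t$. In any window
of $k$ consecutive times, such a $t$ is among the last $m$ survivors of its
class. The density is thus at most $mM/k$.
\item Times with $\|\Ft p(t+s)-p(t+s+1)\|>\eta_M$ for some $0\le s<k$. Here we
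use Lemma \ref{le:stable}.
\end{enumerate}
For each remaining $t$, there are $m$ values of $s$ with
$\|p(t+s)-p(t)\|\le\delta/2$. By eq.~\eqref{eq:shadow}, they satisfy
$\|\Ft^sp(t)-p(t)\|\le\delta$, so Lemma \ref{le:rec} applies to $p(t)$. We also
have $\|\Ft p(t)-p(t+1)\|\le\delta/2$. By the choice of $\cB_0$,
$\|\mu(p(t'))-\mu(x(t'))\|\le\eps$ for all $t'$. Every remaining $t<T-1$
therefore satisfies
\[
\|\mu(x(t+1))-\Phi(\mu(x(t)))\|\le(3+\avg K)\eps .\qedhere
\]
\end{proof}

\section{A Trap Space for All Attractors}

We return to Boolean networks in a subcritical or critical ensemble.

Give a random rule independent inputs of density $\rho$, some of which are
marked. An input is marked and has value $b$ with probability $s_b$, and we put
$u=s_0+s_1$. Let $\Psi_b$ be the probability that the output is $b$ and that the
rule is not constant in the marked inputs. Then $\phi=\Psi_0+\Psi_1$ is the
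probability of a starred output when marks are read as stars. Since
$\avg K<\infty$, two or more marks occur with probability $o(u)$. Dominated
convergence gives, as $u\to0$ and $\rho\to\rho^*$,
\begin{equation}\label{eq:lin}
\Psi_b=\rC s_b+\rI s_{1-b}+o(u),\qquad\phi=ru+o(u).
\end{equation}
In a critical ensemble, symmetry makes $\Psi_b$ a function of $u$ alone, and
\begin{equation}\label{eq:quad}
\phi(u)=u-au^2+O(u^3),\qquad a>0 .
\end{equation}
To see this, let $c_S$ be the fraction of assignments of the inputs outside $S$
that leave the rule nonconstant. The coefficient of $u^2$ is
$\avg{\sum_{j<l}(c_{\{j,l\}}-c_{\{j\}}-c_{\{l\}})}$. A two-input restriction
contributes $-1$ to the bracket if it is XOR or its negation, and $0$
otherwise.

\begin{lemma}\label{le:pair}
For every $\eps>0$ there is a $T$ for which the following is exponentially
likely. For all states $x$ and $y$, some $t\le T$ has
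$|\rho(F^tx)-\rho^*|\le\eps$ and $d(F^tx,F^ty)\le\eps$.
\end{lemma}

\begin{proof}
The pair $(x,y)$ is a state of a network with alphabet $\{0,1\}^2$. Let $\mu^*$
put mass $\rho_b$ on $(b,b)$. We claim that every orbit of the mean field map
$\Phi$ of this network converges to $\mu^*$. Both marginals converge by
eq.~\eqref{eq:M}. Let $d_t$ be the probability that the two coordinates differ.
Changing the inputs one at a time shows that $d_{t+1}\le[r+o(1)]d_t$, which
settles the subcritical case.

In the critical case, let $\hat f(S)$ be the Fourier coefficients of $(-1)^f$.
Symmetry and the standard formulas for noise sensitivity and total influence
\cite{ODonnell14} give
\[
d_{t+1}=\Bigl\langle\sum_S\hat f(S)^2\,\frac{1-(1-2d_t)^{|S|}}2\Bigr\rangle,
\qquad\Bigl\langle\sum_S|S|\hat f(S)^2\Bigr\rangle=r=1 .
\]
Some $S$ with $|S|\ge2$ carries weight, so $d_{t+1}<d_t$ whenever $d_t>0$. By
continuity, $d_t\to0$.

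By compactness, there is an $s$ such that every distribution comes within
$\eps/2$ of $\mu^*$ in at most $s$ iterations. A sequence that follows $\Phi$ for
$s$ steps with small enough errors then comes within $\eps$ of $\mu^*$.
Proposition \ref{pr:mf} provides such a stretch in every trajectory.
\end{proof}

\begin{lemma}\label{le:gap}
If $\delta_0$ is small, then for every $\eps>0$ the following is exponentially
likely. Each ternary fixed point with at most $\delta_0N$ stars has at most
$\eps N$ stars, and its number of ones is within $\eps N$ of $\rho^*N$.
\end{lemma}

\begin{proof}
Let $\hat\Phi$ be the mean field map of $\Fh$. The mean number of ternary fixed
points with $n_b=N\mu_b$ entries equal to $b\in\{0,1,*\}$ is the multinomial
probability
\begin{equation}\label{eq:multi}
N!\prod_{b}\frac{\hat\Phi(\mu)_b^{\,n_b}}{n_b!}\le
e^{-2N\|\mu-\hat\Phi(\mu)\|^2}.
\end{equation}
The only fixed point of $q$ is $\rho^*$. A fixed point of $\hat\Phi$ with small
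$u=\mu_*$ must therefore be close to $(\rho_0,\rho_1,0)$. There,
eqs.~\eqref{eq:lin} and \eqref{eq:quad} give $\phi<u$ for $u>0$. So for small
$\delta_0$, the point $(\rho_0,\rho_1,0)$ is the only fixed point with
$u\le\delta_0$. Compactness and a sum over the $O(N^2)$ values of $\mu$ finish
the proof.
\end{proof}

\begin{lemma}\label{le:explore}
Divide the nodes into classes of sizes $N_b$. Suppose that each slot in some
collection has a known class, and that the sources are independent and uniform
within these classes. Process nodes one at a time, revealing the slots that have
the processed node as source. Each choice may depend on all that has been
revealed. Stop when prescribed numbers $J_b$ of nodes have been processed in the
classes. Then each slot of class $b$ has been revealed with probability
$J_b/N_b$, independently of the other slots. Given the history, the remaining
sources are independent and uniform among the unprocessed nodes of their classes.
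\end{lemma}

\begin{proof}
The last statement holds at every step, by induction. When a node is chosen
among $n$ unprocessed nodes of a class, each remaining slot of that class is
revealed independently with probability $1/n$, whichever node is chosen.
\end{proof}

For a state $x$ and a set $U$ of nodes, let $x^U$ be $x$ with stars on $U$. The
\emph{closure} of a set $V$ at $x$ is the smallest $U\supseteq V$ for which $x^U$
is a trap space. It is obtained by repeatedly adding nodes $i\notin U$ with
$\Fh(x^U)_i\ne x_i$.

\begin{lemma}\label{le:closure}
For every $\delta>0$ there is an $\eps>0$ for which the following is
exponentially likely. Whenever $|\rho(x)-\rho^*|\le\eps$, $d(x,Fx)\le\eps$ and
$|V|\le\eps N$, the closure of $V$ at $x$ has at most $\delta N$ nodes.
\end{lemma}

\begin{proof}
There are arbitrarily small $s_0,s_1>0$ with $\Psi_b<s_b$ for both $b$ at
$\rho=\rho^*$. In the subcritical case, take $s_0=s_1$ in eq.~\eqref{eq:lin}. In
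the critical case, take $s_b=\Psi_b(u)+[u-\phi(u)]/2$ with small $u$. Fix such
values with $s_0+s_1\le\delta$ and $s_b<\rho_b$. Choose $\gamma>0$ so that
$\Psi_b\le s_b-3\gamma$ in a neighborhood of these parameters. Let
$\eps\le\gamma/2$ be small.

Fix $x$ and $V$, and classify the nodes by their values in $x$. Reveal the rules
and the value in every slot, which determines $Y=F(x)$. Call a node infected if
it is in $V$, if $Y_i\ne x_i$, or if its rule is not constant in the slots
revealed so far. Process infected nodes as in Lemma \ref{le:explore}, with quotas
$J_b=\lfloor s_bN\rfloor$. When this is no longer possible, fill the quotas with
arbitrary nodes.

If all infected nodes had been processed before the filling, the closure has at
most $\delta N$ nodes. Otherwise, some class $b$ has more than $s_bN$ infected
nodes. If also $d(x,Y)\le\eps$, the following event $H$ occurs: for some $b$, at
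least $(s_b-\gamma)N$ nodes have $Y_i=b$ and are not constant in their revealed
slots.

By Lemma \ref{le:explore}, the revealed slots are distributed as independent
marks. Hoeffding's inequality then gives $P(H)\le2e^{-8\gamma^2N}$. Moreover, the
joint law of $Y$ and $H$ depends on $x$ only through $\rho(x)$. At most
$e^{h(\eps)N}$ states lie within distance $\eps$ of any $Y$, where $h$ is the
binary entropy. Summing $P(d(x,Y)\le\eps,H)$ over all $x$ with a given $\rho(x)$
thus gives at most $e^{h(\eps)N}P(H)$. We then sum over $\rho(x)$ and $V$. The
total failure probability is at most $2(N+1)e^{[2h(\eps)-8\gamma^2]N}$, which is
exponentially small for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:freeze}]
We may assume $\delta\le\delta_0$. Take $\eps\le\delta$ from Lemma
\ref{le:closure}, and apply Lemmas \ref{le:pair} and \ref{le:gap} with $\eps/4$.
Lemma \ref{le:pair}, used on a pair $(x,Fx)$, gives a state that satisfies the
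conditions of Lemma \ref{le:closure}. Taking the closure of the empty set and
iterating $\Fh$, we obtain a ternary fixed point with at most $\delta N$ stars.
So $z^\circ$ is a small fixed point. By Lemma \ref{le:gap}, its set $U$ of stars
has size at most $\eps N/4$, and every $x\in[z^\circ]$ satisfies the conditions of
Lemma \ref{le:closure}.

Let $y$ be any state, and let $x\in[z^\circ]$. For some $t\le T$, the states
$F^tx\in[z^\circ]$ and $F^ty$ differ on a set $V$ of size at most $\eps N/4$. The
closure of $U\cup V$ at $F^tx$ gives a trap space with at most $\delta N$ stars
that contains both $[z^\circ]$ and $F^ty$. The trajectory of $y$ never leaves it,
which proves the last assertion of the theorem. The iterates of this trap space
decrease to a ternary fixed point $z'\succeq z^\circ$, and the trajectory
eventually enters $[z']$. By maximality, $z'=z^\circ$.
\end{proof}

We record one more consequence of maximality. Let $z$ be a ternary fixed point.
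A slot of an unstarred node is \emph{open} if its source is unstarred and the
output becomes $*$ when this slot alone is changed to $*$. An \emph{open cycle}
is a directed cycle of open slots. Starring the nodes of an open cycle gives a
ternary state $w$ with $\Fh(w)\succeq w$. Suppose that $z=z^\circ$ and that the
cycle has length at most $\eps N/2$. By Lemma \ref{le:closure}, $w$ lies in a
small trap space, whose iterates decrease to a fixed point $z'\succeq w$. This
contradicts maximality. Hence, for some $\eps_0>0$, it is exponentially likely
that
\begin{equation}\label{eq:nocycle}
z^\circ\text{ has no open cycle of length at most }\eps_0N .
\end{equation}

\section{Statistics of the Subcritical Reduced Network}

Here we prove Theorem \ref{th:sub}. Fix a small $\eps>0$. Outside an event of
exponentially small probability, $z^\circ$ is a ternary fixed point that satisfies
eq.~\eqref{eq:nocycle}, with $k\le\eps N$ stars and with $n$ ones, where
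$|n-\rho^*N|\le\eps N$. We bound probabilities for $z^\circ$ by mean numbers of
such fixed points.

By eq.~\eqref{eq:multi}, the mean number of ternary fixed points with given $k$
and $n$ is
\begin{equation}\label{eq:two}
P[\Bin(N,\phi)=k]\;P[\Bin(N-k,q_n)=n],
\end{equation}
where $q_n=\hat\Phi(\mu)_1/(1-\phi)=q(n/N)+O(k/N)$. By eq.~\eqref{eq:lin},
$\phi\le r'k/N$ for some $r'<1$. The Chernoff bound shows that the first factor
is at most $(r'e^{1-r'})^k$. Stirling's formula and Pinsker's inequality bound
the second by
\begin{equation}\label{eq:gauss}
O(N^{-1/2})\exp\{-2[n-(N-k)q_n]^2/N\}.
\end{equation}
Here
\[
n-(N-k)q_n=[1-\dr+o(1)](n-\rho^*N)+O(k),
\]
where the $o(1)$ vanishes as $n/N\to\rho^*$. Since $\dr\le r<1$, the sum of
eq.~\eqref{eq:gauss} over $n$ is $O(k+1)$. This proves eq.~\eqref{eq:tail}.

Now fix $k$. By eq.~\eqref{eq:gauss}, only $n=\rho^*N+O(\sqrt N)$ matters. The
first factor of eq.~\eqref{eq:two} then tends to $(rke^{-r})^k/k!$. By the local
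central limit theorem, the sum of the second factor over $n$ tends to
\begin{equation}\label{eq:lclt}
\int_{-\infty}^\infty\frac{e^{-(1-\dr)^2w^2/(2\rho_0\rho_1)}}
{\sqrt{2\pi\rho_0\rho_1}}\,dw=\frac1{1-\dr}.
\end{equation}

Next, fix a ternary state $z$ with these $k$ and $n$, and condition on
$\Fh(z)=z$. The nodes remain independent, since each is conditioned only on its
own output. With probability tending to $1$, a starred node has exactly one slot
with a starred source. That source is uniform among the $k$ stars. It is copied
or inverted with limiting probabilities $\rC/r$ and $\rI/r$. The law of the
reduced network thus tends to the law $P_k$ described in Theorem \ref{th:sub}.
It is independent of the open cycles, which involve only unstarred nodes.

Consider an unstarred node of value $b$. The mean number of its open slots with
a source of value $b'$ tends to $M_{bb'}\rho_{b'}/\rho_b$, where
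\[
M=\begin{pmatrix}\rC&\rI\\ \rI&\rC\end{pmatrix}.
\]
Given their values, these sources are independent and uniform. The mean number
of open cycles of length $m$ therefore tends to
$\operatorname{tr}M^m/m=[r^m+(\dr)^m]/m$.

Count only the open cycles of length at most $D$ whose nodes have $K\le D$. In
each factorial moment of this count, the lists of disjoint cycles give the
corresponding power of the limiting mean. Lists of overlapping cycles use more
slots than nodes, and contribute $O(1/N)$. The count is thus asymptotically
Poisson. Letting $D\to\infty$, we see that the conditional probability of the
property in eq.~\eqref{eq:nocycle} has upper limit at most
\begin{equation}\label{eq:acyc}
\exp\Bigl[-\sum_{m\ge1}\frac{r^m+(\dr)^m}m\Bigr]=(1-r)(1-\dr).
\end{equation}

The factors $1-\dr$ in eqs.~\eqref{eq:lclt} and \eqref{eq:acyc} cancel. For every
map $R$ of $\{0,1\}^k$ into itself, we obtain
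\[
\limsup_{N\to\infty}P(N'=k,\text{ the reduced network is }R)\le
(1-r)\frac{(rke^{-r})^k}{k!}P_k(R).
\]
The right side sums to $1$, by eq.~\eqref{eq:tree}. The laws on the left are
tight, by eq.~\eqref{eq:tail}, and there are finitely many $R$ for each $k$. So
each probability converges to its bound, and the convergence holds in total
variation. This proves Theorem \ref{th:sub}.

\section{Asymptotes for Critical Networks}

Here we prove Theorem \ref{th:crit}. Constants depend only on the ensemble unless
otherwise indicated. We take $\delta_0$ so small that $\phi(u)\le u-au^2/2$ for
$u\le\delta_0$.

Fix a set $U$ of $k\le\delta_0N$ nodes, and let $u=k/N$. Given a ternary state $z$
with star set $U$, negate each slot whose source has the value $1$ in $z$. By
symmetry, this preserves the law of the network. All unstarred sources now
deliver $0$, while the open slots and the reduced network are unchanged. The
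state $z$ is fixed if the starred outputs are exactly those in $U$ and the other
outputs agree with $z$. Summing over $z$ removes the last condition.

The mean number of ternary fixed points with $k$ stars, and with any given
property of their open slots and reduced network, is therefore
\begin{equation}\label{eq:gauge}
P[\Bin(N,\phi(u))=k]\;P^U(\text{property}).
\end{equation}
Under $P^U$, all unstarred sources deliver $0$, and we condition on the set of
starred outputs being $U$. The nodes are independent under $P^U$. The relative
entropy of a coin of bias $u$ with respect to one of bias $\phi\le u$ is at least
$(u-\phi)^2/(2u)$. Stirling's formula then gives
\begin{equation}\label{eq:bin}
P[\Bin(N,\phi(u))=k]=O\bigl((k+1)^{-1/2}\bigr)\,e^{-a^2k^3/(8N^2)} .
\end{equation}
In particular, $P(N'>N^{3/4})\to0$. From now on, $k\le N^{3/4}$.

\subsection{The Size of the Reduced Network}

Under $P^U$, the $n=N-k$ unstarred nodes have independent, identically
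distributed and bounded numbers of open slots. Their mean is $\tau=1+O(k/N)$,
because it equals $r=1$ at $u=0$. The sources of these slots are independent and
uniform among the $n$ nodes. The mean number of open cycles of length $m$ is at
most $\tau^me^{-m(m-1)/(2n)}$. It is thus exponentially likely that no open cycle
is longer than $\eps_0N$. To exploit eq.~\eqref{eq:nocycle}, it remains to bound
the probability that there is no open cycle at all.

Let $J=\lceil N^{2/3}\rceil$. Apply Lemma \ref{le:explore} to the open slots, with
a single class, and stop when $J$ nodes remain. At each step, choose a node whose
own open slots have all been revealed, if there is one. Let $X$ be the number of
unstarred nodes that still have an unrevealed open slot at the end. By the lemma,
$X$ is binomial, with mean $J[\tau+O(J/N)]$.

If there is no open cycle, the preferred choice is always available. All $X$
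nodes are then among the $J$ that remain. In that case, pick one unrevealed open
slot of each. Given the history, their sources are independent and uniform among
the $J$ nodes. By Cayley's formula for forests with prescribed roots, a fraction
$1-X/J$ of these choices contains no cycle. Hence
\begin{equation}
P^U(\text{no open cycle})\le\avg{|1-X/J|}=O(k/N+N^{-1/3}).
\end{equation}

The reduced network is independent of the open slots under $P^U$. Apart from one
exceptional event of probability $o(1)$, we therefore have, for any set
$\mathcal R$ of reduced networks,
\begin{equation}\label{eq:wk}
P(N'=k,\ \mathcal R)\le w_kP^U(\mathcal R),\qquad
w_k=O\Bigl(\frac{k/N+N^{-1/3}}{\sqrt{k+1}}\Bigr)e^{-a^2k^3/(8N^2)} .
\end{equation}
The sum of all $w_k$ is $O(1)$. The terms with $k<N^{2/3}/B$ sum to
$O(B^{-1/2})$ for large $N$. The terms with $k>BN^{2/3}$ have a sum that tends to
$0$ as $B\to\infty$, uniformly in $N$. This proves the bounds on $N'$.

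By eq.~\eqref{eq:wk}, it now suffices to prove the other assertions under $P^U$,
uniformly for $N^{2/3}/B\le k\le BN^{2/3}$ with $B$ fixed. Constants may depend on
$B$ from here on.

\subsection{The Number of Attractors}

Each node of $U$ has at least one slot with a source in $U$, and these sources
are independent and uniform. The probability of two or more such slots is
$O(u^2)/\phi(u)=O(k/N)=O(k^{-1/2})$. The mean number of multi-input nodes is thus
$O(N^{1/3})$, and Markov's inequality gives the last assertion of the theorem. A
node with one such slot copies or inverts its source, since its output is starred.

The mean number of nodes on directed cycles of the reduced network is at most
\[
\sum_{m\ge1}[1+O(k^{-1/2})]^me^{-m(m-1)/(2k)}=O(\sqrt k).
\]
Two periodic states that agree on these nodes are equal. To see this, go through
the strongly connected components in topological order. Suppose that the two
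states agree on all earlier components. These components evolve autonomously, so
the agreement holds at all later times, and by periodicity also at the preceding
time. If the next component is a single node that is not on a cycle, its values
agree as well. Otherwise, they agree by assumption. Thus $\log_2\Omega_0$ is at
most the number of nodes on cycles. Markov's inequality gives the upper bound on
$\ln\Omega_0$.

For the lower bound, let $Y$ count the loops that consist of single-input nodes
and have a length between $\eta\sqrt k$ and $\sqrt k$. With
$\sigma=1-O(k^{-1/2})$ the probability that a node has a single input,
\[
\avg Y=\sum_{\eta\sqrt k\le m\le\sqrt k}\frac{\sigma^m}m\,
\frac{k(k-1)\cdots(k-m+1)}{k^m}\ge c\ln(1/\eta)-o(1),
\]
where $c>0$ does not depend on $\eta$. Distinct loops of this kind are disjoint,
which gives $\avg{Y(Y-1)}\le\avg Y^2$. By Chebyshev's inequality,
$P^U(Y=0)\le1/\avg Y$, and this is arbitrarily small for small $\eta$.

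Such a loop, of length $m$, evolves autonomously. It permutes its $2^m$ states
with an order that divides $2m$, so it has at least $2^m/(2m)$ cycles. Each of
them is the projection of at least one attractor of the network. Hence
$\ln C\ge m\ln2-\ln2m$ for some $m\ge\eta\sqrt k$. This completes the proof of
Theorem \ref{th:crit}.

\end{document}
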